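# The Ising model between two reservoirs: Fick's law, uphill diffusion and boundary layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Kawasaki dynamics of the nearest-neighbour Ising model on a cylinder of size $N$ in dimension $d\geq2$. The spins on the two faces are resampled independently at rate $K$, with means $-m$ and $m$. Colangeli, Giardinà, Giberti and Vernia found numerically that the stationary current can go uphill, and conjectured that this persists as $N\to\infty$. For exponential exchange rates and fast reservoirs we prove that the current is of order $1/N$, uphill for $m<m_*$ and downhill for $m>m_*$, where $m_*$ solves an explicit Bethe equation. Above the critical temperature $K$ need not depend on $N$, while at every temperature $K\geq K_0\sqrt N$ suffices. Uphill diffusion therefore requires neither a second type of particle nor a bulk phase transition. For the Metropolis dynamics of the simulations, with $K=1$, we prove that an uphill current persists as $N\to\infty$ at high temperature.

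The main tool is Fick's law, with an algebraic error bound, for this non-gradient system. It holds in the whole high-temperature phase and for arbitrary dynamics at the faces.

## 1 Introduction

Section 1.1 describes the problem and the results. Section 1.2 defines the model. Section 1.3 collects known facts about Gibbs measures. Section 1.4 explains how the rest of the paper is arranged.

### 1.1 Background and motivation

A stationary current is *uphill* when it runs from the reservoir with the lower density to the reservoir with the higher density. Floreani, Giardinà, den Hollander, Nandan and Redig [FGHNR21] used duality to prove that this happens in systems of fast and slow particles, and they identified an accompanying boundary layer. Their mechanism needs two types of particles (see also [CGV23]). The question behind this line of work is whether one type suffices when the interaction has short range and the bulk is homogeneous and undriven.

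The natural candidate is the Ising model. Colangeli, Giardinà, Giberti and Vernia [CGGV18] simulated its two-dimensional Kawasaki dynamics at low temperature, with independent spin flips at the boundary. They saw an uphill current when the reservoir magnetization is below a threshold, and they related it to the phase transition. They conjectured that it persists in the thermodynamic limit, with the spontaneous magnetization as limiting threshold. Further simulations appear in [CGVK19]. The theory developed so far concerns Kac potentials [CDP17, B18] or inhomogeneous media [DMP21]. We know of no proof for the nearest-neighbour Ising model.

There are two obstacles. The bulk dynamics is non-gradient and has no known duality. Moreover, the reservoirs violate detailed balance, so they produce entropy at a rate of order $1$ per boundary site, whereas the current is of order $1/N$. Earlier derivations of Fick's law avoid one of these obstacles. They treat gradient systems [ELS90], reversible reservoirs [KLO95], or simple exclusion with non-reversible boundary dynamics [ELX18].

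We prove three results.

1. **Fick's law for arbitrary boundary dynamics** (Theorem 2.2). For $\beta<\beta_c$, the mean of a fixed function of the local density is affine in the position, with slope minus the current. The error decays like a power of the distance to the boundary, uniformly in $N$.

2. **The uphill regime** (Theorems 3.2 and 3.3). For exponential rates and fast reservoirs the threshold is explicit. With free boundary condition it is the largest solution of
$$\operatorname{artanh}m_*=(2d-1)\operatorname{artanh}(m_*\tanh\beta).$$
In $d=2$ it is positive for $\beta>\frac12\log2\approx0.347$, whereas $\beta_c\approx0.441$.

3. **The dynamics of [CGGV18]** (Theorem 3.4). With Metropolis rates, reservoirs of rate $1$ and fixed boundary condition, uphill diffusion persists in the thermodynamic limit for small $\beta$.

We do not settle the conjecture of [CGGV18] in its literal form, which combines Metropolis rates, $K=1$ and $\beta>\beta_c$. For $\beta\geq\beta_c$ we need exponential rates and $K\geq K_0\sqrt N$.

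Several ideas come from earlier work. That exponential rates remain reversible after averaging over fast variables was exploited in [vBS84], and is related to the factorization condition of [GB19]. The entropy estimate in Section 2.2 adapts [HS77]. Section 2.3 is a quantitative version of Varadhan's argument on closed forms, which was carried out without a rate for mixing Gibbs measures in [VY97]. Bounding an error by its increment across scales is a principle of quantitative homogenization [AKM19]. It has produced rates for Poisson and Bernoulli measures in [GGM22, FGW24].

### 1.2 Model

Let $d\geq2$, $N\geq3$ and $\Lambda_N=\{0,\dots,N+1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$. The columns $0$ and $N+1$ are the *faces*. We use both occupation variables $\eta_x\in\{0,1\}$ and spins $\sigma_x=2\eta_x-1$. For $\omega\in[0,1]$ put
$$H=-\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y+\omega\sum_{x_1=0}\sigma_x-\omega\sum_{x_1=N+1}\sigma_x .$$
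The value $\omega=0$ is the free boundary condition, and $\omega=1$ is the fixed boundary condition of [CGGV18].

For a pair of sites $b$, let $\eta^b$ be $\eta$ with the two spins exchanged, and write $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. For a nearest-neighbour bond $b$ and $\beta>0$ put
$$c_b=\Phi(\beta\nabla_bH),\qquad L_b=c_b\nabla_b,\qquad L=\sum_bL_b .$$
Here $\Phi$ is continuous and positive, with $\Phi(E)=e^{-E}\Phi(-E)$. The *exponential rates* are $\Phi(E)=e^{-E/2}$, and the *Metropolis rates* are $\Phi(E)=1\wedge e^{-E}$.

**Definition 1.1 [Ising model with independent reservoirs].** Let $m\in(0,1)$ and $K\in(0,\infty)$. Spins are exchanged according to $L$. In addition, each spin of the right face is resampled at rate $K$ from the law with mean $m$, and each spin of the left face from the law with mean $-m$. Let $\mu$ be the unique stationary measure. The *stationary current* is
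$$J=\mu\big(c_{\{x,x+e_1\}}(\eta_x-\eta_{x+e_1})\big),$$
which does not depend on $x$. It is *uphill* if $J>0$. ♠

### 1.3 Gibbs measures

On $\mathbb Z^d$, let $B_n=[-n,n]^d\cap\mathbb Z^d$. We omit integer parts. A function *lives on* $A$ if it depends only on the spins in $A$. Translations are denoted by $\tau_z$, and $\bar b$ is the bond $b$ together with its neighbouring sites. The semigroup of $L$ is $P_t$, and that of $L_Q=\sum_{b\subset Q}L_b$ is $P^Q_t$.

For $\beta<\beta_c$, let $\nu=\nu_\lambda$ be the Gibbs measure with formal weight $\exp(-\beta H+\lambda\sum_x\eta_x)$. Put $\rho=\rho(\lambda)=\nu(\eta_0)$ and $q=e^{-|\lambda|}$, so that $q\asymp\rho(1-\rho)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$. We use three conditional expectations:

- $\nu(\cdot\mid A)$ conditions on the spins in $A$;
- $E_A$ conditions on the spins outside $A$;
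- $\Pi_n$ conditions on the spins outside $B_n$ and on the number of particles in $B_n$. It does not depend on $\lambda$.

Each $L_b$ is symmetric. By the Markov property,
$$\nu(L_bf\mid A)=L_b\,\nu(f\mid A)\qquad\text{if }\bar b\subset A.\tag{1.1}$$

We use the following known facts. The constants are uniform in $\lambda$ and in $\beta\leq\beta_0<\beta_c$.

**(G1) Mixing.** For disjoint finite sets $A,B$,
$$\Big|\log\frac{\nu(\eta_A\mid\eta_B)}{\nu(\eta_A)}\Big|\leq C\sum_{x\in A,\,y\in B}e^{-c|x-y|}.$$
This remains true after conditioning on other spins or adding external fields. It follows from [DSS23, Theorem 1.1] and [ABF87] by changing one spin at a time. In particular, $|\mathrm{Cov}(\eta_x,\eta_y)|\leq Cqe^{-c|x-y|}$. Since this also bounds variances under tilting, the density in $B_k$ is sub-Gaussian with variance proxy $Ck^{-d}$.

**(G2) Kawasaki gap** [LY93, CM00]. The spectral gap of $L_{B_n}$ is at least $cn^{-2}$, for every boundary condition and particle number. Thus
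$$\|f-\Pi_nf\|^2\leq Cn^2\sum_{b\subset B_n}\|\nabla_bf\|^2.$$

**(G3) Heat-bath gap** [DSVW04]. For every finite set $Q$,
$$\|f-E_Qf\|^2\leq C\sum_{z\in Q}\|f-E_zf\|^2.$$
Indeed, (G1) gives a gap for the dynamics with blocks of a fixed size. On such a block, $\nu$ is comparable to a product measure uniformly in $\lambda$.

**(G4) Long jumps** [SY95]. If $x$ and $y$ are joined by a path of length $n$ made of at most $d$ straight segments, then
$$\|\nabla_{\{x,y\}}f\|^2\leq Cn\sum_{b\in\text{path}}\|\nabla_bf\|^2.$$
This holds at every temperature, with $C=C(d,\beta)$, and conditionally on the spins off the path.

**(G5) Finite speed of propagation** [L85]. If $V$ lives on $B_n$, $k\geq Ct$ and $Q\supset B_{n+k}$, then
$$\|P_tV-P_t^QV\|_\infty\leq Cn^de^{-ck}\|V\|_\infty.$$

A local function $V$ is *balanced* if $\nu_\lambda(V)=0$ for all $\lambda$. Examples are the differences $h-\tau_zh$ and the current $j=c_{\{0,e_1\}}(\eta_0-\eta_{e_1})$.

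**Lemma 1.2 [Canonical expectations].**

(a) *If $V$ is balanced and lives on $B_{n/2}$, then $\|\Pi_nV\|_\infty\leq Ce^{-cn}\|V\|_\infty$.*

(b) *If $F$ lives on $B_{\sqrt n}$, then $\Pi_nF\leq\sup_\lambda\nu_\lambda(F)+Cn^{-1/4}\|F\|_\infty$.*

### 1.4 Outline

Section 2 proves Fick's law using only stationarity away from the faces. Section 3 determines which chemical potential an independent reservoir imposes on the bulk, and deduces the direction of the current. Appendix A proves Lemma 1.2.

## 2 Fick's law for arbitrary boundary dynamics

Section 2.1 states the result. Section 2.2 bounds the entropy production at distance $r$ from the faces. Section 2.3 proves a linear estimate in equilibrium. Section 2.4 combines the two and sums over dyadic distances. The number of dyadic scales grows with $N$, which is why the linear estimate must come with a rate.

### 2.1 The stationary profile

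**Definition 2.1 [Bulk stationarity].** A probability measure $\mu$ on $\{0,1\}^{\Lambda_N}$ is *bulk stationary* if it is invariant under translations in the periodic directions and $\mu(LF)=0$ for every $F$ living on the columns $2,\dots,N-1$. ♠

No assumption is made about the dynamics on the faces. For a column $x$ we write $\tau_x=\tau_{xe_1}$ and $r(x)=x\wedge(N+1-x)$. The current $J=\mu(\tau_xj)$ is the same for all $1\leq x\leq N-1$. Put $a=1/(8d+8)$, and let $\bar\eta(x)$ be the particle density in $xe_1+B_{r(x)^a}$.

**Theorem 2.2 [Fick's law].** *Let $\beta\leq\beta_0<\beta_c$, and let $V$ be balanced with $\|V\|_\infty\leq1$. There are constants $\alpha,C>0$ and a function $\varphi_V$ on $[0,1]$, with $|\varphi_V(s)-\varphi_V(t)|\leq C|s-t|^{1/2}$, such that the following holds. For every $N$, every bulk stationary $\mu$, and all columns $x<y$ with $r=r(x)\wedge r(y)\geq C$,*
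$$\Big|\sum_{z=x}^{y-1}\mu(\tau_zV)-\mu\big(\varphi_V(\bar\eta(x))\big)+\mu\big(\varphi_V(\bar\eta(y))\big)\Big|\leq Cr^{-\alpha}.\tag{2.1}$$
*The constants depend only on $d,\Phi,\beta_0$ and the range of $V$. In particular,*
$$\Big|(y-x)J-\mu\big(\varphi(\bar\eta(x))\big)+\mu\big(\varphi(\bar\eta(y))\big)\Big|\leq Cr^{-\alpha},\tag{2.2}$$
*where $\varphi(\rho(\lambda))=\int_{-\infty}^\lambda\kappa$ and $\kappa$ is the Green–Kubo conductivity*
$$\kappa(\lambda)=\tfrac12\nu_\lambda\big(c_{\{0,e_1\}}(\eta_0-\eta_{e_1})^2\big)-\int_0^\infty dt\sum_{z\in\mathbb Z^d}\langle\tau_zj,P_tj\rangle .$$

### 2.2 Entropy production and local equilibrium

Let $\mu$ be bulk stationary, with marginals $\mu_A$. For $\bar b\subset A$ put
$$D_b(A)=\sum_{\eta\in\{0,1\}^A}\Big(\sqrt{\mu_Ac_b(\eta)}-\sqrt{\mu_Ac_b(\eta^b)}\Big)^2 .$$
By convexity, $D_b(A)$ increases with $A$. For $G$ living on $A$, symmetrization and the Cauchy–Schwarz inequality give
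$$|\mu(L_bG)|\leq C\sqrt{D_b(A)}\;\mu\big((\nabla_bG)^2\big)^{1/2}.\tag{2.3}$$
Let $I_r$ be the union of the columns with $r(x)\geq r$, and put $\mathcal S(r)=N^{1-d}\sum_{\bar b\subset I_r}D_b(I_r)$.

**Lemma 2.3 [Entropy production].** *At every temperature, $\mathcal S(r)\leq C/r$ for $r\geq2$, and $|J|\leq C/N$.*

*Proof.* By mixing $\mu$ with a small multiple of the Gibbs measure on $\Lambda_N$ and passing to the limit, we may assume that $\mu>0$. Let $I=I_r$, and let $f$ be the density of $\mu_I$ with respect to the zero-field Gibbs measure on $I$ with free boundary condition. Then $\sum_b\mu(L_b\log f)=0$. A bond with $\bar b\subset I$ contributes at most $-2D_b(I)$.

There are $O(N^{d-1})$ other bonds that meet $I$, and they satisfy $\bar b\subset I_{r-2}$. For such a bond write $p=\mu_{I_{r-2}}c_b$. Its contribution is at most
$$\sum_{\eta:\,p(\eta)>p(\eta^b)}\big(p(\eta)-p(\eta^b)\big)\Big(C+\log_+\frac{\mu_I(\eta^b)}{\mu_I(\eta)}\Big).$$
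We have $\log_+^2t\leq t$. Also $\mu\big(\mu_I(\eta^b)/\mu_I(\eta)\big)\leq2$, because on $I$ the map $\eta\mapsto\eta^b$ agrees with one of at most two fixed bijections. By Cauchy–Schwarz, the contribution is at most $C\sqrt{D_b(I_{r-2})}$.

Summing over $b$ and using the monotonicity of $D_b$, we obtain $\mathcal S(r)\leq C$ and $\mathcal S(r)^2\leq C(\mathcal S(r-2)-\mathcal S(r))$. Hence $1/\mathcal S(r)\geq1/\mathcal S(r-2)+c$, which proves the first claim. Applying (2.3) with $G=\eta_x$ in the middle half of the cylinder gives $NJ^2\leq C/N$. ∎

**Lemma 2.4 [Local equilibrium].** *If $\beta<\beta_c$, $r(x)\geq r$ and $F$ lives on $B_{r^a}$, then*
$$\mu(\tau_xF)\leq\sup_\lambda\nu_\lambda(F)+Cr^{-a}\|F\|_\infty .$$

*Proof.* Put $n=r^{4a}$ and move the origin to $xe_1$. Let $f$ be the density of $\mu$ with respect to $\nu_0$ on $B_{n+1}$. By (G2) and Lemma 2.3, $\|\sqrt f-\Pi_n\sqrt f\|^2\leq Cn^{d+1}/r=Cr^{-1/2}$. Therefore
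$$|\mu(F-\Pi_nF)|=\big|\langle f-(\Pi_n\sqrt f)^2,F-\Pi_nF\rangle\big|\leq Cr^{-1/4}\|F\|_\infty .$$
Now use Lemma 1.2(b). ∎

### 2.3 A Liouville estimate

In this section and the next, $R$ is a large parameter. A quantity is *negligible* if it is $O(R^{-p})$ for every $p$. Put
$$p_x=E_x\eta_x,\qquad \xi=\sqrt q\,\frac{\eta_0-p_0}{p_0(1-p_0)},\qquad s_i(u)=\langle u,\xi-\tau_{e_i}\xi\rangle .$$
We call $s_1(u),\dots,s_d(u)$ the *slopes* of $u$. Note that $p_x\asymp\rho$, $1-p_x\asymp1-\rho$, $\|\xi\|\leq C$ and $\|\xi\|_\infty\leq Cq^{-1/2}$.

The next result concerns a function that is almost harmonic, has an almost translation-invariant gradient, and has almost zero slopes. Such a function is almost orthogonal to every balanced function.

**Proposition 2.5 [Liouville estimate].** *There is a $\gamma>0$ with the following property. Let $A>0$, $R\geq R_0(A)$, $q\geq R^{-A}$ and $\varepsilon=R^{-3d}$. Let $u$ be a local function and put $W_b=L_bu$. Suppose that:*

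(i) *$\|u\|\leq R^A$, and $\|W_b\|\leq1$ for $b\subset B_R$;*

(ii) *$\|W_{b+z}-\tau_zW_b\|\leq\varepsilon$ for $b,b+z\subset B_R$;*

(iii) *$|\sum_b\langle W_b,F\rangle|\leq\varepsilon\|F\|$ for all $F$ living on $B_R$;*

(iv) *$|s_i(u)|\leq\varepsilon$ for all $i$.*

*Then $|\langle u,V\rangle|\leq R^{-\gamma}\|V\|_\infty$ for every balanced $V$ living on $B_{R^\gamma}$.*

*Proof.* Define the increasing function
$$e(n)=\sum_{i=1}^d\|\nu(W_{\{0,e_i\}}\mid B_n)\|^2\leq d .$$
We will find constants $\delta',\vartheta\in(0,1)$, independent of $A$ and $\lambda$, such that
$$e(\delta'r)\leq\max\{\vartheta\,e(7r),R^{-1}\},\qquad\sqrt R\leq r\leq R/8.\tag{2.4}$$

This suffices. Iterating (2.4) gives $e(\sqrt R)\leq CR^{-2\gamma_0}$ for some $\gamma_0\in(0,\frac12]$. Let $n=R^\gamma$. By Lemma 1.2(a), $\langle u,V\rangle$ differs negligibly from $\langle(1-\Pi_{2n})\nu(u\mid B_{2n+1}),V\rangle$. By (G2), (1.1) and (ii), the latter is at most $Cn^{1+d/2}R^{-\gamma_0}\|V\|_\infty$. The claim follows for small $\gamma$.

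To prove (2.4), write $\mathcal E=e(7r)$ and assume that $\mathcal E\geq R^{-1}$. Put $s=\delta r$ and $k=\delta'r$, where $0<\delta'\ll\delta\ll1$ will be chosen at the end. The constants $C$ below do not depend on $\delta,\delta'$. We write a bond as $b=\{x_b,x_b+e_i\}$.

**Step 1: Reduction to boundary terms.** Put $v=(1-\Pi_{3r})\nu(u\mid B_{3r+1})$. For $b\subset B_{3r}$ we have $L_bv=\nu(W_b\mid B_{3r+1})$. By (ii) and (G2),
$$\|\nabla_bv\|\leq C\sqrt{\mathcal E}\quad(b\subset B_{3r}),\qquad\|v\|\leq Cr^{1+d/2}\sqrt{\mathcal E}.\tag{2.5}$$

Apply (iii) to $F=\nu(v\mid B_r)$. Bonds disjoint from $B_r$ contribute $0$. If $\bar b\subset B_r$, then $L_bF=\nu(W_b\mid B_r)$, and so
$$\langle W_b,F\rangle=\langle L_bF,F\rangle\leq-c\|\nu(W_b\mid B_r)\|^2.$$
Let $\partial$ be the set of the $O(r^{d-1})$ remaining bonds. Using (ii) for the bonds in $B_{r/2}$, we get
$$cr^de(k)\leq\sum_{b\in\partial}\langle\nu(W_b\mid B_r),v\rangle+o(r^d\mathcal E).\tag{2.6}$$

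**Step 2: Decomposition into spin flips.** For $b\in\partial$, put $W_b'=\nu(W_b\mid B_r\cup\bar b)$. Then $\|W_b'\|\leq C\sqrt{\mathcal E}$. By (1.1), $W_b'$ is in the range of $L_b$, so
$$|\langle W'_b,v\rangle|\leq C\|W_b'\|\,\|\nabla_bv\|\leq C\mathcal E.\tag{2.7}$$

Moreover, $W'_b$ is close to a function of range $2k$. By (ii) and Pythagoras' theorem, $\nu(W_b\mid x_b+B_{7r})$ and $\nu(W_b\mid x_b+B_k)$ are within distance $\sqrt{\mathcal E-e(k)}+2\varepsilon$ of each other. Condition both on $B_r\cup\bar b$ and apply (G1) to the second. This shows that $W'_b$ is within $L^2$-distance
$$\Delta=\sqrt{\mathcal E-e(k)}+o(\sqrt{\mathcal E})$$
of a function $W''_b$ living on $(x_b+B_{2k})\cap(B_r\cup\bar b)$.

Now let $w$ be any function living on $B_r\cup\bar b$. Put $Q_1=\emptyset$ and $Q_n=(x_b+B_n)\setminus B_r$ for $2\leq n\leq k$. By (G1),
$$\|E_{Q_n}w-\nu(w\mid B_r)\|\leq Ce^{-cn}\|w\|.$$
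Hence $w_n=E_{Q_{n-1}}w-E_{Q_n}w$ satisfies $\|w_n\|\leq Ce^{-cn}\|w\|$ and $E_{Q_n}w_n=0$. By (G3), the solution of $\sum_{z\in Q_n}(1-E_z)\Psi_n=w_n$ with $E_{Q_n}\Psi_n=0$ satisfies
$$\sum_{z\in Q_n}\|(1-E_z)\Psi_n\|^2\leq C\|w_n\|^2.$$
Put $U_{b,z}(w)=\sum_{n:\,z\in Q_n}(1-E_z)\Psi_n$. These functions are linear in $w$, live on $B_{r+k+2}$, and satisfy
$$\sum_zU_{b,z}(w)=w-E_{Q_k}w,\qquad E_zU_{b,z}(w)=0,\qquad\sum_z\|U_{b,z}(w)\|\leq C\|w\|.\tag{2.8}$$
By construction, $U_{b,z}(W_b'')$ lives on $x_b+B_{2k}$.

Write $U_{b,z}=U_{b,z}(W_b')$. Up to a negligible error,
$$\nu(W_b\mid B_r)=W_b'-\sum_zU_{b,z}.\tag{2.9}$$
In view of (2.7), it remains to bound $\sum_{b\in\partial}\sum_z\langle U_{b,z},v\rangle$.

**Step 3: Replacing flips by exchanges.** Divide $\partial$ into $O(\delta^{1-d})$ patches, each of diameter $O(s)$ and with $O(s^{d-1})$ bonds. For a patch $P$, let $Y$ be the set of even sites of a cube of side $s$ that lies in $B_{2r}\setminus B_{r+s}$ within distance $Cs$ of $P$. For $y\in Y$ put
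$$\alpha_y^1=\frac{1-\eta_y}{1-p_y},\qquad\alpha_y^0=\frac{\eta_y}{p_y},\qquad\zeta^\iota=\frac1{|Y|}\sum_{y\in Y}(1-\alpha^\iota_y),\quad\iota\in\{0,1\}.$$

Let $U=U_{b,z}$ with $b\in P$. Since $E_zU=0$, we can write $U=G\,(\eta_z-p_z)$, where $G$ depends neither on $\eta_z$ nor on $\eta_Y$. Consequently,
$$\|U\eta_z\|\leq C\sqrt{1-\rho}\,\|U\|,\qquad\|U(1-\eta_z)\|\leq C\sqrt\rho\,\|U\|.\tag{2.10}$$
The function $Z_y=U\eta_z\alpha_y^1+U(1-\eta_z)\alpha^0_y$ therefore satisfies $\|Z_y\|\leq C\|U\|$. It vanishes when $\eta_z=\eta_y$. Its other two values, multiplied by their conditional probabilities, are $\pm Gp_z(1-p_z)$. So $Z_y$ has mean zero given $\eta_z+\eta_y$ and all other spins. By (G4) and (2.5),
$$|\langle Z_y,v\rangle|\leq\|Z_y\|\,\|\nabla_{\{z,y\}}v\|\leq Cs\sqrt{\mathcal E}\,\|U\|.$$

Put $X_P^1=\sum_{b\in P}\sum_zU_{b,z}\eta_z$ and $X_P^0=\sum_{b\in P}\sum_zU_{b,z}(1-\eta_z)$. Then $\nu(X_P^0)=-\nu(X_P^1)$ and $\zeta^1-\zeta^0=q^{-1/2}|Y|^{-1}\sum_{y\in Y}\tau_y\xi$. Averaging $U-Z_y$ over $y\in Y$ gives
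$$\sum_{b\in P}\sum_z\langle U_{b,z},v\rangle=O(s^d\mathcal E)+\sum_{\iota=0,1}\big\langle(X_P^\iota-\nu X_P^\iota)\zeta^\iota,v\big\rangle+\frac{\nu(X^1_P)}{\sqrt q\,|Y|}\sum_{y\in Y}\langle\tau_y\xi,v\rangle.\tag{2.11}$$
Summed over the patches, the first term is $O(\delta r^d\mathcal E)$.

**Step 4: The fluctuation term.** Split $W_b'=W_b''+(W_b'-W_b'')$ in the definition of $X_P^1$. By (2.8) and (2.10), the second parts contribute at most $C\sqrt{1-\rho}\,s^{d-1}\Delta$ to its norm. The first parts give functions living on the boxes $x_b+B_{2k}$. By (G1), each of them has negligible correlation with all but $Ck^{d-1}$ of the others. Since $d\geq2$,
$$\|X_P^1-\nu X_P^1\|\leq C\sqrt{1-\rho}\;s^{d-1}\big(\Delta+\sqrt{k\mathcal E/s}\big).$$

Given the spins outside $Y$, the variable $X^1_P$ is fixed, and $\zeta^1$ is an average of independent centred variables. Its conditional second moment is at most $C/((1-\rho)s^d)$. The same statements hold for $\iota=0$, with $\rho$ in place of $1-\rho$. By (2.5), the second term of (2.11), summed over the patches, is at most
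$$C\delta^{-d/2}r^d\sqrt{\mathcal E}\,\big(\Delta+\sqrt{k\mathcal E/s}\big).$$

**Step 5: The mean term.** Let $D=\xi-\tau_{e_i}\xi$ and $D'=(1-\Pi_{r/2})D$. By Lemma 1.2(a), $D-D'$ is negligible. For $y\in B_{2r}$ we have $\langle\tau_yD',v\rangle=\langle\tau_yD',u\rangle$. By (G2) and (ii),
$$|\langle D',\tau_{-y}u-u\rangle|\leq Cr^{1+d/2}\varepsilon.$$
Together with (iv), this gives $|\langle\tau_yD,v\rangle|\leq Cr^{1+d/2}\varepsilon$. Telescoping, we find that
$$\langle\tau_y\xi,v\rangle=\langle\xi,v\rangle+o(r\sqrt{\mathcal E}),\qquad y\in B_{2r}.$$
Since $\nu(U\eta_z)=\langle U,\eta_z-p_z\rangle$, we have $|\nu(X_P^1)|\leq Cs^{d-1}\sqrt{q\mathcal E}$. Hence the third terms of (2.11) sum to
$$q^{-1/2}\langle\xi,v\rangle\sum_P\nu(X_P^1)+o(r^d\mathcal E).$$

Let $\mathcal N$ be the centred number of particles in $B_{3r}$. Then $\nu(U_{b,z}\eta_z)=\langle U_{b,z},\mathcal N\rangle$ and $\langle W_b',\mathcal N\rangle=0$. By (2.9), up to a negligible error,
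$$\sum_P\nu(X^1_P)=-\sum_{b\in\partial}\langle W_b,\nu(\mathcal N\mid B_r)\rangle .$$
For $b\notin\partial$ we have $L_b\nu(\mathcal N\mid B_r)=0$, by (1.1). The sum may therefore be extended to all bonds, and (iii) bounds it by $C\varepsilon\sqrt{qr^d}$. Since $|\langle\xi,v\rangle|\leq C\|v\|$, the third terms of (2.11) sum to $o(r^d\mathcal E)$.

**Step 6: Conclusion.** Inserting these bounds into (2.6), we obtain
$$e(k)\leq\Big(C\delta+C\delta^{-d/2}\sqrt{\delta'/\delta}+o(1)\Big)\mathcal E+C\delta^{-d/2}\sqrt{\mathcal E(\mathcal E-e(k))}.$$
Choose $\delta$, then $\delta'$, then $R_0$, so that the bracket is at most $\frac12$. The ratio $t=e(k)/\mathcal E$ then satisfies $t\leq\frac12+C'\sqrt{1-t}$. Hence $t\leq\vartheta$ for some $\vartheta<1$, which is (2.4). ∎

### 2.4 From microscopic to macroscopic

For balanced $V$ define the *response coefficients*
$$\kappa_i^t(V;\lambda)=-\sum_{x\in\mathbb Z^d}x_i\,\mathrm{Cov}_\lambda(\eta_x,P_tV),\qquad1\leq i\leq d .$$
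The sum converges by (G1) and (G5). For local $h$ we have $\sum_x\mathrm{Cov}(\eta_x,P_th)=\frac d{d\lambda}\nu_\lambda(h)$. Therefore
$$\kappa_i^t(h-\tau_{e_l}h)=\mathbf 1_{\{i=l\}}\tfrac d{d\lambda}\nu_\lambda(h).\tag{2.12}$$

Let $V$ have fixed range, with $\|V\|_\infty\leq1$, and let $t\geq1$. Each covariance in the sum is at most $Cq$, and at most $Cqe^{-c|x|}$ for $|x|\geq Ct$. It is also Lipschitz in $\lambda$, with constant $C(t+|x|)^d$. Interpolating between these bounds gives
$$|\kappa^t_i(V;\lambda)|\leq Cqt^{C},\qquad|\kappa_i^t(V;\lambda)-\kappa_i^t(V;\lambda')|\leq Ct^C|\lambda-\lambda'|^{1/2}.\tag{2.13}$$
In the same way, $\rho'(\lambda)$ is $\frac12$-Hölder. By the FKG inequality, $\rho'(\lambda)\geq cq$.

Put $T=R^{8d}$, $\ell=T^2$ and $Q=B_{3\ell}$.

**Proposition 2.6 [Fluctuation–dissipation decomposition].** *Let $V$ be as in Theorem 2.2. The limits $\kappa_i=\lim_{t\to\infty}\kappa^t_i(V;\cdot)$ exist and satisfy $|\kappa_i|\leq C\sqrt q$. Put $\varphi_i(\rho(\lambda))=\int_{-\infty}^\lambda\kappa_i$.*

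*For every large $R$ there are functions $h_i$ living on $B_{R-1}$, with $\|h_i\|_\infty\leq C$, and a function $G$ living on $B_{3\ell+1}$, with $\|G\|_\infty\leq\ell^C$, that have the following properties. Writing*
$$V'=V-\sum_{i=1}^d(h_i-\tau_{e_i}h_i),\qquad\bar V=|B_\ell|^{-1}\sum_{z\in B_\ell}P^Q_T\tau_zV',$$
*the norm $\|\bar V-L_QG\|_\infty$ is negligible, and for all $\lambda$,*
$$\nu_\lambda\big(|h_i-\varphi_i(\rho)|\big)\leq CR^{-c},\qquad\nu_\lambda(\Gamma)\leq CR^{-c},\quad\text{where }\ \Gamma=\ell^d\sum_{b\subset Q}(\nabla_bG)^2 .$$

*Proof.* Fix a large constant $A$. In Step 1 we assume that $q\geq R^{-A}$.

**Step 1: Smoothing.** Call a local function $g$ *admissible* if $\sum_{b\subset Q}\|\nabla_bg\|^2\leq C\ell^d$ and $\|g\|\leq C\ell^{1+d/2}$. Put
$$\mathcal Ag=|B_\ell|^{-1}\sum_{z\in B_\ell}\tau_{-z}P_T^Qg .$$
After division by a constant, $u=\mathcal Ag$ satisfies (i)–(iii) of Proposition 2.5.

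- Condition (i) holds because the semigroup decreases both the norm and the Dirichlet form.
- In (ii), the two averages differ in a fraction $O(R/\ell)$ of their terms. The difference therefore has norm $O(\sqrt{R/\ell})$.
- For (iii), the spectral theorem gives $\|L_QP_T^Qg\|^2\leq C\ell^d/T$. By (G1), $|B_\ell|^{-1}\sum_z\tau_zF$ has variance at most $C(R/\ell)^d\|F\|^2$. Thus $|\langle u,LF\rangle|\leq C\sqrt{R^d/T}\,\|F\|$.

Applying (G2) and Lemma 1.2(a) with $n=\log^2R$, we also get $|s_i(\mathcal Ag)|\leq C(\log R)^{d+2}$.

The functions $g^i=-q^{-1/2}\sum_{x\in Q}x_i(\eta_x-\rho)$ are admissible. Let $\tilde V$ be balanced and live on $B_R$. Since $\sum_x\mathrm{Cov}(\eta_x,P_t\tilde V)=0$, (G1) and (G5) give
$$\langle\mathcal AP^Q_{t-T}g^i,\tilde V\rangle=q^{-1/2}\kappa_i^t(\tilde V)+\text{negligible}\cdot\|\tilde V\|_\infty,\qquad T\leq t\leq2T.\tag{2.14}$$
Note that $\sum_x\mathrm{Cov}(\eta_x,\xi)=\sqrt q$. By (2.12), the slope vector of $\mathcal AP^Q_{t-T}g^i$ is thus $e_i$, up to a negligible error.

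We may therefore apply Proposition 2.5 to $\mathcal A\big(g-\sum_is_i(\mathcal Ag)g^i\big)$, divided by $C(\log R)^{d+2}$. For admissible $g$ and balanced $\tilde V$ living on $B_{R^\gamma}$, this yields
$$|\langle\mathcal Ag,\tilde V\rangle|\leq C(\log R)^{d+2}\Big(R^{-\gamma}\|\tilde V\|_\infty+q^{-1/2}\max_i|\kappa_i^T(\tilde V)|\Big).\tag{2.15}$$

**Step 2: Convergence of the response coefficients.** Apply Proposition 2.5 to $\mathcal A(P_{t-T}^Qg^i-g^i)$, whose slopes are negligible. By (2.14),
$$|\kappa^t_i(V)-\kappa_i^T(V)|\leq C\sqrt q\,R^{-\gamma},\qquad T\leq t\leq2T.$$
For $q<R^{-A}$ the same bound follows from (2.13), provided $A$ is large. Summing over dyadic values of $T$, we find that $\kappa_i$ exists and that
$$|\kappa_i^t(V)-\kappa_i|\leq C\sqrt q\,t^{-c},\qquad|\kappa_i|\leq C\sqrt q,\qquad t\geq1,\ \lambda\in\mathbb R.\tag{2.16}$$

**Step 3: Construction of $h_i$.** Let $S$ be a small power of $R$. Let $\chi(\lambda)\in[0,1]$ be a $1$-Lipschitz cutoff that equals $1$ for $q\geq S^{-C_1}$ and $0$ for $q\leq S^{-C_1}/e$. For $C_1$ large, (2.13) and (2.16) give $|\chi\kappa_i^S(V)-\kappa_i|\leq C\sqrt q\,S^{-c}$. Define
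$$\psi_i(\rho(\lambda))=\int_{-\infty}^\lambda\chi\,\kappa^S_i(V).$$
Then $\|\psi_i-\varphi_i\|_\infty\leq CS^{-c}$. By (2.13), $\psi_i'$ is $\frac12$-Hölder on $[0,1]$, with constant $CS^{C_2}$.

Let $k=R^\gamma/2$, let $\bar\eta_k$ be the density in $B_k$, and put $h_i=\psi_i(\bar\eta_k)$. The Taylor remainder
$$h_i-\psi_i(\rho)-\psi_i'(\rho)(\bar\eta_k-\rho)$$
has norm at most $CS^{C_2}k^{-3d/4}$. By (G1), $|\sum_x\mathrm{Cov}(\eta_x,F)|\leq C\sqrt{qk^d}\,\|F\|$ for $F$ living on $B_k$. Hence
$$\Big|\tfrac d{d\lambda}\nu_\lambda(h_i)-\chi\kappa_i^S(V)\Big|\leq C\sqrt q\,S^{C_2}k^{-d/4}.$$
Choose $S$ such that $S^{C_2}=k^{d/8}$. By (2.12) and (2.16),
$$|\kappa_i^T(V')|\leq C\sqrt q\,R^{-c}.\tag{2.17}$$

Since $|\varphi_i'(\rho)|\leq C(\rho(1-\rho))^{-1/2}$, the function $\varphi_i$ is $\frac12$-Hölder. This gives the stated bounds on $h_i$.

**Step 4: Construction of $G$.** Put
$$G=-\int_0^\infty dt\,P_t^Q(\bar V-\Pi_{3\ell}\bar V).$$
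This function does not depend on $\lambda$. It satisfies $\Pi_{3\ell}G=0$ and $L_QG=\bar V-\Pi_{3\ell}\bar V$, and $\Pi_{3\ell}\bar V$ is negligible by Lemma 1.2(a). Canonical probabilities are at least $e^{-C\ell^d}$. By (G2), the integrand is therefore bounded by $C\min\{1,e^{C\ell^d-ct/\ell^2}\}$, and so $\|G\|_\infty\leq C\ell^{d+2}$.

Let $q\geq R^{-A}$. By (G2), $\ell^d\nu(\Gamma)^{-1/2}G$ is admissible. By (2.15) and (2.17),
$$c\,\ell^{-d}\nu(\Gamma)\leq-\langle G,L_QG\rangle=-\langle\mathcal AG,V'\rangle\leq CR^{-c}\ell^{-d}\nu(\Gamma)^{1/2}.$$
If $q<R^{-A}$, then $\nu(\Gamma)\leq q\ell^C$, because $\nabla_bG$ vanishes when the two spins of $b$ agree. This is at most $R^{-1}$ for large $A$. ∎

*Proof of Theorem 2.2.* Take $\varphi_V=\varphi_1$. First suppose that $r\leq r(z)\leq2r$ for all $z\in[x,y]$. Let $R$ be a power of $r$ so small that $3\ell+1\leq r^a$ and $(\ell+\|\Gamma\|_\infty)r^{-a}\leq R^{-1}$. By Lemma 2.4, $\mu(\tau_z\Gamma)\leq CR^{-c}$. By (2.3), Cauchy–Schwarz and Lemma 2.3,
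$$\sum_{z=x}^{y-1}|\mu(\tau_zL_QG)|\leq CR^{-c}\sum_{z=x}^{y-1}\Big(\ell^{-d}\sum_{b\subset ze_1+Q}D_b(I_{r/2})\Big)^{1/2}\leq CR^{-c}\sqrt{r\,\mathcal S(r/2)}\leq CR^{-c}.$$
The same bound holds with $\bar V$ in place of $L_QG$.

We now remove the semigroup and the average from $\bar V$. For $t\leq T$ and $w\in B_\ell$, (G5) shows that $P_t^Q\tau_wV'$ differs negligibly from a function living on $B_{2\ell}$. On such functions $L_Q=L$. By bulk stationarity, removing $P^Q_T$ causes only a negligible error. Removing the average changes the sum over $z$ by $O(\ell)$ terms near its two ends. Each of these is $O(r^{-a})$, by Lemma 2.4 applied to $\pm V'$. Hence
$$\Big|\sum_{z=x}^{y-1}\mu(\tau_zV')\Big|\leq CR^{-c}.$$

In $V'$, the differences with $i\geq2$ have mean zero by translation invariance, and those with $i=1$ telescope. By Lemma 2.4 and Proposition 2.6, $\mu(\tau_xh_1)$ differs from $\mu(\varphi_V(\bar\eta(x)))$ by at most $Cr^{-c}$, and the same holds at $y$. This proves (2.1) for such intervals.

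A general interval splits into intervals of this kind, with at most two for each dyadic value of the distance to the faces. The errors form a geometric series, and (2.1) follows.

Finally, take $V=j$. Then $\kappa_1^0(j)=\frac12\nu(c_{\{0,e_1\}}(\eta_0-\eta_{e_1})^2)$. By the symmetry of $L$ and summation by parts, $\frac d{dt}\kappa^t_1(j)=-\sum_z\langle\tau_zj,P_tj\rangle$. This identifies $\kappa$. ∎

## 3 The system with independent reservoirs

We return to Definition 1.1. Section 3.1 treats exponential rates with $K=\infty$. Section 3.2 determines the direction of the current for finite $K$. Section 3.3 treats Metropolis rates. Section 3.4 discusses the threshold and the boundary layer.

### 3.1 Infinitely fast reservoirs

In Sections 3.1 and 3.2 the rates are exponential. We call the columns $1,\dots,N$ *inner*. The inner configuration changes in two ways: by an exchange across an inner bond, or by a flip in column $1$ or $N$ caused by an exchange with a face.

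For such a transition $t$, let $\bar c_t$ be its rate averaged over independent face spins with means $-m$ and $m$. We define the model with $K=\infty$ as the chain with rates $\bar c_t$. Its stationary measure, extended by independent face spins, is bulk stationary. Put
$$\theta=\operatorname{artanh}(m\tanh\beta),\qquad\lambda(m)=2\big[\operatorname{artanh}m-\beta\omega-(2d-1)\theta\big].\tag{3.1}$$
Let $\nu^\circ$ be the probability measure on inner configurations with weight
$$\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y-\theta\sum_{x_1=1}\sigma_x+\theta\sum_{x_1=N}\sigma_x\Big).$$

**Proposition 3.1 [Effective chemical potential].** *The averaged exchange rates are reversible for $\nu^\circ$. The averaged flip rates in column $N$ are reversible for $\nu^\circ e^{\lambda(m)\sum_x\eta_x}$, and those in column $1$ for $\nu^\circ e^{-\lambda(m)\sum_x\eta_x}$.*

*Proof.* By symmetry it suffices to consider the right end. If $\sigma'$ is a spin with mean $m$, then
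$$\mathbb E\,e^{\beta s\sigma'}=\cosh\beta+sm\sinh\beta=\text{const}\cdot e^{\theta s},\qquad s=\pm1.$$
The exponential rate of an exchange is a product over the neighbouring spins. For an inner bond, averaging therefore replaces each neighbouring face spin by a field $\theta$. This proves the first claim.

Let $x_1=N$, and let $\Sigma_x$ be the sum of the spins at the inner neighbours of $x$. A flip at $x$ requires the adjacent face spin to equal $-\sigma_x$. That face spin feels the field $\omega$ and has $2d-2$ neighbours in the face. Hence
$$\bar c_x=\text{const}\cdot\frac{1-m\sigma_x}2\,e^{-\beta\sigma_x\Sigma_x}\,e^{\sigma_x(\beta\omega+(2d-2)\theta)}=\text{const}'\cdot e^{-\sigma_x(\beta\Sigma_x+\theta+\lambda(m)/2)}.$$
This proves the second claim. ∎

As a function of $\operatorname{artanh}m\in(0,\infty)$, $\lambda$ is strictly convex, starts at $-2\beta\omega$ and tends to $\infty$. So there is a unique $m_*\in[0,1)$ such that
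$$\lambda(m)<0\ \text{ for }0<m<m_*,\qquad\lambda(m)>0\ \text{ for }m_*<m<1.$$
Moreover, $m_*>0$ if and only if $\omega>0$ or $(2d-1)\tanh\beta>1$.

### 3.2 The stationary current

**Theorem 3.2 [Uphill regime at every temperature].** *Let $\beta>0$ and $m\neq m_*$. There are constants $K_0,c,C>0$, depending only on $d,\beta,\omega,m$, such that for all $N\geq3$ and $K_0\sqrt N\leq K\leq\infty$,*
$$\frac cN\leq J\leq\frac CN\quad\text{if }m<m_*,\qquad-\frac CN\leq J\leq-\frac cN\quad\text{if }m>m_*.\tag{3.2}$$

*Proof.* Lemma 2.3 gives $|J|\leq C/N$. We prove the lower bounds in three steps.

**Step 1: The face spins are almost independent.** Let $\delta^2$ be the maximum, over face sites $w$, of
$$\mu\big[(\mu(\sigma_w\mid\text{all other spins})-m_w)^2\big],$$
where $m_w=\pm m$ is the mean prescribed at $w$. Consider a bounded function that involves a bounded number of face spins. Its conditional expectation given the inner configuration is within $C\delta$, in $L^2(\mu)$, of its average over independent face spins. This is seen by replacing one face spin at a time. We claim that
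$$\delta^2\leq C\big(K^{-2}+(KN)^{-1}\big).\tag{3.3}$$

For $K=\infty$ we have $\delta=0$, so let $K<\infty$. Let $\lambda_x$ be affine in $x_1$, equal to $-\lambda(m)$ in column $1$ and to $\lambda(m)$ in column $N$. Let $\pi$ be the product of the independent face spins and the normalized measure $\nu^\circ e^{\sum_x\lambda_x\eta_x}$. Put $f=\mu/\pi$ and $c_b^*(\eta)=c_b(\eta^b)\pi(\eta^b)/\pi(\eta)$.

Test stationarity with $\log f$, and use $s\log(t/s)\leq t-s-(\sqrt t-\sqrt s)^2$. The resampling is reversible for $\pi$, and its Dirichlet form at $\sqrt f$ is at least $cKN^{d-1}\delta^2$. We obtain
$$cKN^{d-1}\delta^2\leq\sum_b\mu(c_b^*-c_b).$$

Suppose that $b=\{x,y\}$ avoids the columns $0,1,N,N+1$. Then $c^*_b=c_be^{(\lambda_y-\lambda_x)(\eta_x-\eta_y)}$, so its term is $O(|J|/N+N^{-2})=O(N^{-2})$.

For each of the $O(N^{d-1})$ other bonds, the average of $c_b^*-c_b$ over independent face spins is $O(1/N)$. For bonds within a face it is zero, by the definition of $c_b^*$. For the rest, this follows from Proposition 3.1. Each of these bonds thus contributes $O(\delta+1/N)$. Hence $K\delta^2\leq C\delta+C/N$, which gives (3.3).

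**Step 2: The current dominates the entropy production.** The inner marginal $\mu'$ is stationary for the rates obtained by conditioning on the inner configuration. Write these rates as $\bar c_t(1+\epsilon_t)$. Then $-1\leq\epsilon_t\leq C$ and $\mu'(\epsilon_t^2)\leq C\delta^2$. Also $\epsilon_t=0$ unless $t$ involves column $1$ or $N$.

For an unordered pair $\{\eta,\eta^t\}$, let $p,p'$ be the two values of $\mu'\bar c_t$, and let $\epsilon,\epsilon'$ be the two values of $\epsilon_t$. Test stationarity with $\log(\mu'/\nu^\circ)$. Particles enter on the left and leave on the right at net rate $N^{d-1}J$, so Proposition 3.1 gives
$$\sum_t\sum_{\text{pairs}}\big(p(1+\epsilon)-p'(1+\epsilon')\big)\log\frac p{p'}=-2\lambda(m)N^{d-1}J.$$

Each summand is at least $c(\sqrt p-\sqrt{p'})^2-C(p\epsilon^2+p'\epsilon'^2)$. To see this, assume that $p\geq p'$ and fix a large constant $C_1$.

- If $p\leq C_1p'$, use Young's inequality.
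- If $p>C_1p'$ and $\epsilon\geq-\frac12$, the summand is at least $cp$.
- If $p>C_1p'$ and $\epsilon<-\frac12$, the summand is at least $-Cp\geq-4Cp\epsilon^2$.

With $\mathcal D=N^{1-d}\sum_t\sum_{\text{pairs}}(\sqrt p-\sqrt{p'})^2$, we conclude that
$$c\,\mathcal D\leq-\lambda(m)J+C\delta^2.\tag{3.4}$$

**Step 3: The entropy production is at least $c/N$.** Let $x$ and $y$ be the left and right ends of an inner row, and put $g=\sqrt{\mu'/\nu^\circ}$. Fix all other spins, and let $g_{00},g_{10},g_{01},g_{11}$ be the values of $g$ as a function of $(\eta_x,\eta_y)$. Put $z=e^{\lambda(m)/2}\neq1$. The four linear forms
$$g_{10}-z^{-1}g_{00},\qquad g_{01}-zg_{00},\qquad g_{11}-zg_{10},\qquad g_{10}-g_{01}$$
vanish simultaneously only at $0$. Their squares therefore sum to at least $c(g_{00}^2+g_{10}^2+g_{01}^2+g_{11}^2)$.

Integrate this inequality against $\nu^\circ$. By Proposition 3.1 and translation invariance, the first three squares contribute at most $C\mathcal D$. By (G4), the fourth contributes at most $CN\mathcal D$; the fields $\pm\theta$ change the conditional law of the row only by a bounded factor. Since $\nu^\circ(g^2)=1$, we get $\mathcal D\geq c/N$.

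By (3.3), $\delta^2\leq C/(K_0N)$ for $K_0\geq1$. For large $K_0$, (3.4) thus gives $-\lambda(m)J\geq c/N$. ∎

For fixed $K$, the error $\delta^2$ in (3.4) exceeds the current once $N$ is large. Theorem 2.2 overcomes this.

**Theorem 3.3 [Uphill regime for reservoirs of fixed rate].** *Let $0<\beta<\beta_c$. Then, with no relation imposed between $N$ and $K$,*
$$\lim_{N,K\to\infty}NJ=\int_{\lambda(m)}^{-\lambda(m)}\kappa(\lambda)\,d\lambda.\tag{3.5}$$
*If $m\neq m_*$, then there are $K_0,c,C>0$ such that (3.2) holds for all $K\geq K_0$ and all $N\geq3$.*

*Proof.* Let $N,K\to\infty$, where $K=\infty$ is allowed. By (3.3), (3.4) and Lemma 2.3, $\mathcal D\to0$. Hence every local limit point of $\mu'$, seen from the right end, satisfies detailed balance for each averaged exchange and for each averaged flip in the last column.

A flip at any site can be produced by exchanging its spin with one in the last column, flipping there, and exchanging back. By Proposition 3.1, the limit point is therefore a Gibbs measure on the half-space, with chemical potential $\lambda(m)$ and boundary field $\theta$. By (G1), this measure is unique and approaches $\nu_{\lambda(m)}$ exponentially fast away from the boundary. Consequently,
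$$\lim_{r\to\infty}\lim_{N,K\to\infty}\mu\big(\varphi(\bar\eta(N+1-r))\big)=\varphi\big(\rho(\lambda(m))\big).\tag{3.6}$$
The same holds at the left end, with $-\lambda(m)$. Applying (2.2) with $x=r$ and $y=N+1-r$ gives (3.5).

By Theorem 3.2 with $K=\infty$, the limit in (3.5) is positive for $m<m_*$ and negative for $m>m_*$. This proves (3.2) for large $K$ and $N\geq N_0$. Theorem 3.2 covers $N<N_0$. ∎

### 3.3 Metropolis rates

The dynamics of [CGGV18] with fixed boundary condition corresponds to Metropolis rates, $d=2$ and $K=\omega=1$.

**Theorem 3.4 [Uphill regime for Metropolis rates].** *Take Metropolis rates. Fix $K\in(0,\infty)$, $\omega\in[0,1]$ and $t>0$, and let $m=t\beta$. Then*
$$\lim_{\beta\downarrow0}\limsup_{N\to\infty}\Big|\frac{NJ}\beta-(\omega-t)\Big|=0.$$
*In particular, if $t<\omega$ and $\beta$ is small, then the current is uphill and of order $1/N$ for all large $N$.*

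*Proof.* Consider any sequence along which $\beta\to0$ and $N\to\infty$. Test stationarity with $\log(\mu/e^{-\beta H})$. The exchanges satisfy detailed balance for $e^{-\beta H}$, and the resampling does so up to a factor $e^{O(\beta)}$. The sum of $(\sqrt p-\sqrt{p'})^2$ over all pairs of opposite probability fluxes $p,p'$ is therefore at most $C\beta N^{d-1}$. So every local limit point of $\mu$ near a face is invariant under all exchanges and under flips on that face. It must be the Bernoulli$(\frac12)$ product measure.

Write the current across a bond from column $z$ to column $z+1$ as $\eta_z-\eta_{z+1}+\beta V_z$. The functions $V_z$ are uniformly bounded and converge to $-(\nabla_bH)_+(\eta_z-\eta_{z+1})$. Under the Bernoulli$(\frac12)$ measure, this limit has mean
$$-\tfrac14\,\mathbb E[\nabla_bH\mid\eta_z=1,\eta_{z+1}=0].$$
This equals $\omega/2$ for $z\in\{0,N\}$ and $0$ otherwise.

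Stationarity at the faces gives $\mu(\eta_0-\eta_{N+1})=-m-2J/K$. Summing the currents along a row, we get
$$\Big(N+1+\frac2K\Big)\frac J\beta=-t+\sum_{z=0}^N\mu(V_z).$$
For fixed $r$, the terms within distance $r$ of the faces sum to $\omega+o(1)$. The other terms are translates of one balanced function of fixed range. The constants in Theorem 2.2 are uniform for small $\beta$. By (2.1), the Hölder bound on $\varphi_V$, and the local convergence at both faces, these terms sum to $O(r^{-c})+o(1)$. Letting $r\to\infty$ completes the proof. ∎

### 3.4 Discussion: the threshold and the boundary layer

**Uphill diffusion without a phase transition.** For $\omega=0$ there is no external field anywhere in the system. In $d=2$, solving $\lambda(m_*)=0$ gives
$$m_*=\coth\beta\,\sqrt{\frac{e^{2\beta}-2}{e^{2\beta}+2}},\qquad\beta>\tfrac12\log2 .$$
In every $d\geq2$ we have $(2d-1)\tanh\beta_c>1$, because $1/\tanh\beta_c$ is at most the connective constant of $\mathbb Z^d$ [F67]. Theorem 3.3 thus yields uphill diffusion on an interval of temperatures at which the Gibbs measure is unique.

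**Comparison with the simulations.** For $d=2$ and $\beta=\omega=1$, formula (3.1) gives $m_*\approx0.99932$. The threshold measured in [CGGV18], with Metropolis rates, $K=1$ and side length $40$, is $0.99931$. The spontaneous magnetization is approximately $0.99928$. In the regime of Theorem 3.2, the threshold is thus close to the spontaneous magnetization but not equal to it.

**The boundary layer.** The mean magnetization of the right face is $m+2J/K$, which is positive in the uphill regime. For $\beta<\beta_c$ and large $K$, the proof of (3.6) shows that the magnetization at a fixed distance from that face is close to $2\rho(\lambda(m))-1$, which is negative. The sign is reversed within a layer whose width does not grow with $N$. Between the two layers, Fick's law (2.2) holds.

**Remark 3.5 [Open problems].** For fixed $K$ we have not shown that $NJ$ converges as $N\to\infty$. We have only confined its limit points to a small interval. For $\beta\geq\beta_c$ the facts (G1)–(G3) fail, and the direction of the current for fixed $K$ and $N\to\infty$ remains open. ♠

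## Appendix A. Canonical expectations

We prove Lemma 1.2, assuming that $n$ is large and $\|V\|_\infty=\|F\|_\infty=1$. Fix a boundary condition outside $B_n$ and a value $n_0$ of the number $\mathcal N$ of particles in $B_n$. The empty and the full box are handled by letting $\lambda\to\mp\infty$. In the other cases, let $\tilde\nu_\lambda$ be the Gibbs measure on $B_n$ with this boundary condition, and choose $\lambda$ such that $\tilde\nu_\lambda(\mathcal N)=n_0$. By particle–hole symmetry we may assume that $\lambda\leq0$. Put $v=q|B_n|\asymp n_0$. By (G1), $\mathrm{Var}(\mathcal N)\leq Cv$.

We first show that
$$\tilde\nu_\lambda(\mathcal N=n_0)\geq cn^{-C}.\tag{A.1}$$
Given the spins on the even sites, $\mathcal N$ is a constant plus a sum of independent Bernoulli variables with total variance of order $v$. With probability at least $\frac12$, its conditional mean is within $C\sqrt v$ of $n_0$. If $v$ exceeds a large constant, the local limit theorem for Bernoulli sums gives the lower bound $c/\sqrt v$. If $v$ is bounded, then so is $n_0$, and each configuration with $n_0$ particles has probability at least $c(cq)^{n_0}\geq cn^{-C}$.

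*Proof of (a).* Consider the entire function $G(s)=\tilde\nu_\lambda(Ve^{s(\mathcal N-n_0)})$. Put $s_0=\min\{2\pi,\epsilon\sqrt{n/v}\}$, with $\epsilon>0$ small. The variance bound at the chemical potentials $\lambda+\operatorname{Re}s$ gives
$$|G(s)|\leq e^{C\epsilon^2n},\qquad|s|\leq s_0.$$
For real $s$ we gain the factor $|\tilde\nu_{\lambda+s}(V)|\leq Ce^{-cn}$, by (G1) and because $V$ is balanced. The two-constants theorem on each half-disc therefore gives $|G(it)|\leq Ce^{-c'n}$ for $|t|\leq s_0/2$, provided $\epsilon$ is small.

For $s_0/2<|t|\leq\pi$, condition on the even sites and on $B_{n/2}$. Independence of the remaining spins gives $|G(it)|\leq e^{-cvt^2}\leq e^{-c'n}$. By Fourier inversion,
$$|\tilde\nu_\lambda(V\mathbf 1_{\{\mathcal N=n_0\}})|\leq Ce^{-c'n}.$$
Dividing by (A.1) proves (a). ∎

*Proof of (b).* Let $\bar F$ be the average of $\tau_zF$ over $z\in B_{n/4}\cap\lceil4\sqrt n\rceil\mathbb Z^d$. There are at least $cn$ terms. Since $F-\bar F$ is balanced, (a) allows us to replace $F$ by $\bar F$. By (G1), the joint law of the terms under $\tilde\nu_\lambda$ has density at most $2$ with respect to that of independent copies of $F$ under $\nu_\lambda$. Hoeffding's inequality gives
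$$\tilde\nu_\lambda\big(\bar F>\nu_\lambda(F)+n^{-1/4}\big)\leq2e^{-c\sqrt n}.$$
Together with (A.1), this proves (b). ∎
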